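# Local models for the Hilbert eigenvariety at cuspidal weight one points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an $R=\mathcal T$ theorem at cuspidal parallel weight one points of the Hilbert eigenvariety, for every totally real field and every prime $p$. We assume only that the Artin representation stays irreducible over the $p$-cyclotomic tower. No regularity, residual or transcendence hypothesis is needed. The local ring is cut out by a regular sequence in a product of Segre cones and an affine space. We deduce a necessary and sufficient criterion for smoothness, the conjecture of Darmon, Lauder and Rotger on irregular weight one forms, and the Bellaïche–Dimitrov smoothness theorem for exotic forms over real quadratic fields.

## 1. Introduction

Let $F$ be a totally real field of degree $d$ and $p$ any prime. Let $P$ be the set of primes of $F$ above $p$, and put $n_\mathfrak p=[F_\mathfrak p:\mathbb Q_p]$. Let $f$ be a cuspidal Hilbert newform of parallel weight one. A finite slope $p$-stabilization of $f$ is ordinary, and defines a point $x$ of the reduced cuspidal eigenvariety $\mathcal E$ of [AIP].

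Let $\rho:G_F\to \mathrm{GL}_2(\mathcal O)$ be the Artin representation of $f$. Here $\mathcal O$ is the ring of integers of a finite extension $E/\mathbb Q_p$ containing the eigenvalues of $\rho$, which we enlarge as needed. Put $\chi=\det\rho$ and $V=\mathrm{ad}^0\rho\otimes E$.

For $\mathfrak p\in P$ we have $\rho|_{G_\mathfrak p}\otimes E=\psi'_\mathfrak p\oplus\psi_\mathfrak p$, where $\psi_\mathfrak p$ is the unramified character given by the $U_\mathfrak p$-eigenvalue. Put $P_{\rm irr}=\{\mathfrak p:\psi'_\mathfrak p=\psi_\mathfrak p\}$. We call $f$ *regular* if $P_{\rm irr}=\emptyset$, and *exotic* if $\rho$ has projective image $A_4$, $S_4$ or $A_5$.

Twisting by characters of the cyclotomic $\mathbb Z_p$-extension gives $\widehat{\mathcal O}_{\mathcal E,x}\simeq\mathcal T[[Z]]$, where $\mathcal T$ is the completed local ring of the locus of determinant $\chi$. It has dimension $d$. For $F=\mathbb Q$, twisting also identifies $\mathcal T$ with the completed local ring of the eigencurve.

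### Previous results

* For $F=\mathbb Q$ and $f$ regular, Bellaïche and Dimitrov [BD] proved smoothness.
* For $F=\mathbb Q$ and $f$ irregular with CM, Betina and Dimitrov [BeD] determined $\mathcal T$. They proved $R_{\rm red}=\mathcal T$ and the conjecture of [DLR] in this case.
* For the other irregular forms over $\mathbb Q$, Betina, Maksoud and Pozzi [BMP] determined $\mathcal T$ and deduced that conjecture and a multiplicity two theorem. They *assume* that two $p$-adic regulators do not vanish. For exotic forms this would follow from the weak $p$-adic Schanuel conjecture.
* For $F\ne\mathbb Q$, Betina [Be] and Deo [De] treated various regular dihedral forms. Betina, Deo and Fité [BDF] proved smoothness at regular CM points, and étaleness at regular exotic or CM points when $F/\mathbb Q$ is Galois. Both results assume the $p$-adic Schanuel conjecture, or Leopoldt-type and regulator hypotheses that follow from it.

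To my knowledge, for $F\neq\mathbb Q$ the local ring had not been described at irregular cuspidal points, and there was no unconditional smoothness theorem at exotic points.

### New results

In §2 we define a nearly ordinary deformation ring $R$ that makes sense at irregular points. In §6 we define a matrix of $p$-adic logarithms of units with $d$ rows, and we write its rank as $d-\delta$. Put
$$\Sigma_m=E[[X_{ij}:1\le i\le2,\ 1\le j\le m]]/(2\times2\text{ minors}).$$
Consider the condition

**(Irr)** $\rho$ is absolutely irreducible on $G_{F(\mu_{p^\infty})}$.

It fails only if $\rho$ is induced from a quadratic extension of $F$ inside $F(\mu_{p^\infty})$. In particular it holds for all exotic forms.

**Theorem A.** *Assume (Irr). Then $R\simeq\mathcal T$, and $\mathcal T$ is flat over weight space. Moreover $\mathcal T$ is the quotient, by a regular sequence, of a power series ring over $\widehat\bigotimes_{\mathfrak p\in P_{\rm irr}}\Sigma_{2n_\mathfrak p+2}$. Consequently:*

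1. *$\mathcal T$ is Cohen–Macaulay of type $\prod_{P_{\rm irr}}(2n_\mathfrak p+1)$ and has multiplicity at least $\prod_{P_{\rm irr}}(2n_\mathfrak p+2)$. It is a complete intersection if $f$ is regular, and is not Gorenstein otherwise.*
2. *$\mathcal T$ has embedding dimension $d+\delta+\sum_{P_{\rm irr}}(2n_\mathfrak p+1)$. Thus $\mathcal E$ is smooth at $x$ if and only if $f$ is regular and $\delta=0$.*

**Theorem B.**

1. *Let $f$ be exotic, and suppose that $F/\mathbb Q$ is Galois or that the projective image is $A_5$. Then $\delta\le d/3$. In particular, over a real quadratic field, $\mathcal E$ is smooth at an exotic point if and only if the point is regular.*
2. *The weak $p$-adic Schanuel conjecture implies $\delta=0$ for all $F$ and $f$. It therefore implies that $\mathcal E$ is smooth at every regular cuspidal weight one point.*

**Theorem C.** *Let $F=\mathbb Q$ and let $f$ be any irregular cuspidal weight one newform. Let $\mathfrak m$ be its ideal in the full Hecke algebra.*

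1. *The eigencurve at $x$ has embedding dimension $4$ and Cohen–Macaulay type $3$.*
2. *Conjecture 4.1 of [DLR] holds. That is, the space $S_1^\dagger[\mathfrak m^2]$ of overconvergent weight one forms killed by $\mathfrak m^2$ has dimension $4$, and its subspace $\{a_1=a_p=0\}$ is naturally isomorphic to $H^1(\mathbb Q,V)$.*
3. *For odd $p$, let $\mathcal H$ be the completion at $x$ of the ordinary étale cohomology of the Hida tower. Then $\mathcal H/\mathfrak m\mathcal H\simeq\rho\oplus\rho$, and Ohta's exact sequence for $\mathcal H$ does not split over $\mathcal T$.*

We do not prove $\delta=0$ unconditionally in general. That statement contains open cases of Leopoldt's conjecture (see the end of §6).

**Method.** We carry out Taylor–Wiles–Kisin patching at the characteristic zero point $x$, using an ultrafilter as in Pan [P] and Newton–Thorne [NT]. At an Artin point the local deformation rings are determinantal. The Selmer computation reduces to Dirichlet's unit theorem and the finiteness of class numbers. The use of Cohen–Macaulay local rings to remove nilpotents follows Snowden [S], and Theorem C(3) is modelled on a mod $p$ result of Calegari and Geraghty [CG]. Ordinarity conditions of the form (1) below go back to Calegari–Specter and Wake–Wang-Erickson.

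## 2. Deformation rings

Fix a finite Galois extension $H/\mathbb Q$ containing $F$ such that $\rho$ is trivial on $G_H$. Let $S$ be a finite set of places of $F$ containing those above $p\infty$, those dividing the level, and those ramified in $H$. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Below, $B$ denotes an Artinian local $E$-algebra with residue field $E$, with its $p$-adic topology.

**Lemma 1.** *If $v\nmid p$ is finite and $\rho_B$ lifts $\rho|_{G_v}$, then $\rho_B|_{I_v}$ factors through $\rho(I_v)$.*

*Proof.* By Grothendieck's monodromy theorem, an open subgroup of $I_v$ acts through the exponential of a nilpotent operator. Frobenius scales this operator by the norm of $v$. The eigenvalues of Frobenius are roots of unity, so the operator is zero. Hence $\rho_B(I_v)$ is finite, and it injects into $\mathrm{GL}_2(E)$ because $1+M_2(\mathfrak m_B)$ is torsion-free. ∎

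Let $R$ pro-represent the following data: a continuous deformation $\rho_B$ of $\rho$ to $G_S$ with determinant $\chi$, and continuous lifts $\psi_{\mathfrak p,B}$ of the $\psi_\mathfrak p$, such that
$$\big(\rho_B(g)-\mathrm{tr}\rho_B(g)+\psi_{\mathfrak p,B}(g)\big)\big(\rho_B(h)-\psi_{\mathfrak p,B}(h)\big)=0\qquad(g,h\in G_\mathfrak p).\tag1$$
Put $t=\mathrm{tr}\rho_B$ and extend it linearly. Since $\rho_B(G_F)$ spans $M_2(B)$, condition (1) is equivalent to
$$t\big(k\,(g-t(g)+\psi_{\mathfrak p,B}(g))\,(h-\psi_{\mathfrak p,B}(h))\big)=0\qquad(k\in G_F,\ g,h\in G_\mathfrak p).\tag2$$

We use the theorem of Nyssen and Rouquier. Over a complete local $E$-algebra, a two-dimensional pseudocharacter of any group, with absolutely irreducible reduction, is the trace of a representation that is unique up to conjugacy. In particular $R$ is topologically generated by the traces and the values of the characters.

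Let $C_\mathfrak p$ pro-represent the pairs $(\rho_B,\psi_{\mathfrak p,B})$ satisfying (1), where now $\rho_B:G_\mathfrak p\to\mathrm{GL}_2(B)$ is a framed lift with determinant $\chi$. For regular $\mathfrak p$, let $\mathfrak b_\mathfrak p\subset V$ be the stabilizer of the line $\psi'_\mathfrak p$. For irregular $\mathfrak p$, put $\mathfrak b_\mathfrak p=V$.

**Lemma 2.** *Let $n=n_\mathfrak p$. If $\mathfrak p$ is regular, (1) says that $\rho_B|_{G_\mathfrak p}$ has a free rank one quotient $\psi_{\mathfrak p,B}$, and $C_\mathfrak p$ is a power series ring in $2n+3$ variables. If $\mathfrak p$ is irregular, then $C_\mathfrak p\simeq\Sigma_{2n+2}$.*

*Proof.* Put $J_g=\rho_B(g)-\psi_{\mathfrak p,B}(g)$. The first factor in (1) is minus the adjugate of $J_g$. So (1) says that all $2\times2$ minors of all the matrices $(J_g\,|\,J_h)$ vanish.

Suppose $\mathfrak p$ is regular. Some column of some $J_g$ is unimodular, and the minors vanish exactly when all columns lie on the line it spans. This proves the first assertion. Local duality gives $H^2(G_\mathfrak p,\mathfrak b_\mathfrak p)=0$. Hence $C_\mathfrak p$ is formally smooth, of dimension $1+\dim Z^1(G_\mathfrak p,\mathfrak b_\mathfrak p)=2n+3$ by the Euler characteristic formula.

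Suppose $\mathfrak p$ is irregular. After twisting, $\rho|_{G_\mathfrak p}$ is trivial. Choose $g_0,\dots,g_n\in G_\mathfrak p$ such that evaluation gives $\mathrm{Hom}(G_\mathfrak p,E)\simeq E^{n+1}$. Since $H^2(G_\mathfrak p,E)=0$, the functor of all pairs, without condition (1), is formally smooth. Evaluation at the $g_i$ therefore identifies it with the formal completion of $(\mathrm{SL}_2\times\mathbb G_m)^{n+1}$ at the identity. The map $(\gamma,u)\mapsto\gamma-u$ from $\mathrm{SL}_2\times\mathbb G_m$ to $M_2$ is étale at $(1,1)$. So the entries of $J=(J_{g_0}|\cdots|J_{g_n})$ are coordinates on this functor.

It remains to show that the columns of every $J_g$ lie in the column span $W$ of $J$. The Zariski closure over $E$ of the image of $\psi_{\mathfrak p,B}^{-1}\rho_B$ is unipotent. The $g_i$ span its abelianization, so they generate a Zariski dense subgroup. The $\gamma$ with $(\gamma-1)B^2\subset W$ form a Zariski closed subgroup containing the images of the $g_i$. It therefore contains the whole image. ∎

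The ring $\Sigma_m$ is the completed cone over the Segre variety $\mathbb P^1\times\mathbb P^{m-1}$. It is Cohen–Macaulay of dimension $m+1$, type $m-1$ and multiplicity $m$, and is singular only at the vertex [BV]. Hence
$$C=\widehat\bigotimes_{\mathfrak p\in P}C_\mathfrak p$$
is a Cohen–Macaulay domain of dimension $2d+3|P|$, being the completion at the origin of a product of geometrically integral cones. A power series ring over $C$ is regular at every prime that contains none of the ideals $\mathfrak m_{C_\mathfrak p}$ with $\mathfrak p\in P_{\rm irr}$.

## 3. Input from Hida theory

Let $D/F$ be a quaternion algebra split at all finite places and at exactly $\epsilon\in\{0,1\}$ real places, where $\epsilon\equiv d\pmod 2$. Shrink the tame level so that its image in the adjoint group is neat, and enlarge $S$ accordingly.

Write the cyclotomic character as $\omega\nu^2$, where $\omega$ has finite order and $\nu$ factors through the cyclotomic $\mathbb Z_p$-extension. We use weight two forms with central character $\chi\omega^{-1}$. We twist their Galois representations by $\nu^{-1}$, so that these have determinant $\chi$.

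Let $Q$ be a finite set of primes $q\notin S$ whose norms satisfy $|q|\equiv1\pmod{p^N}$. Let $\Delta_q$ be the quotient of $(\mathcal O_F/q)^\times$ of order $p^N$, and put $\Delta_Q=\prod_q\Delta_q$. At $q\in Q$ take as level the kernel of the map from the Iwahori subgroup to $\Delta_q$ given by the ratio of the diagonal entries. At $p$ take the matrices that are upper unipotent modulo $p^m$.

Let $M_Q$ be the ordinary part of $\varprojlim_m H_\epsilon$ of the resulting Shimura sets or curves, with $\mathcal O$-coefficients and the given central character. Define $M_Q^0$ in the same way with Iwahori level at $Q$. Let $\mathbf T_Q\subset\mathrm{End}(M_Q)$ be the closed $\mathcal O$-algebra generated by the $T_v$ for $v\notin S\cup Q$ and by the operators attached to $\mathrm{diag}(u,1)$, for $u\in F_v^\times$ and $v\in P\cup Q$. We omit $Q$ when it is empty.

We use the following standard facts.

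**(M1)** There is a continuous pseudocharacter $t:G_{S\cup Q}\to\mathbf T_Q$ of determinant $\chi$. There are continuous characters $\Psi_\mathfrak p:G_\mathfrak p\to\mathbf T_Q^\times$ and $\eta_q:G_q\to\mathbf T_Q^\times$. The values of these maps topologically generate $\mathbf T_Q$. The pair $(t,\Psi_\mathfrak p)$ satisfies (2), and $t|_{G_q}=\eta_q+\chi\eta_q^{-1}$. On inertia, $\eta_q$ gives the action of $\Delta_q$.

This is the existence of Galois representations for weight two forms, with local-global compatibility [Ca, Ta, Wi, H2].

**(M2)** Choose $\gamma_1,\dots,\gamma_d$ in the inertia groups above $p$, with $n_\mathfrak p$ of them at $\mathfrak p$, lifting $\mathbb Z_p$-bases of the groups $1+p^2\mathcal O_{F_\mathfrak p}$. Let $\Lambda=\mathcal O[[w_1,\dots,w_d]]$ act by $1+w_j=\Psi_\mathfrak p(\gamma_j)$. Then $M_Q$ is finite free over $\Lambda[\Delta_Q]$, and its $\Delta_Q$-coinvariants are $M_Q^0$.

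This is Hida's control theorem [H1]; compare [KT, §6]. No residual hypothesis enters. The covering groups act freely, and ordinary homology is concentrated in degree $\epsilon$, because $U_p$ is divisible by $p$ on $H_0$ and $H_2$ of a curve.

**(M3)** For Frobenius elements $\varphi_q$ put
$$\theta_Q=\prod_{q\in Q}\big((1+|q|)^2\chi(\varphi_q)-|q|\,t(\varphi_q)^2\big).$$
There are maps $\alpha:M^{\oplus2^{|Q|}}\to M_Q^0$ and $\beta:M_Q^0\to M^{\oplus2^{|Q|}}$ that commute with the values of $t$ and $\Psi_\mathfrak p$ and satisfy $\alpha\beta=\theta_Q$ and $\beta\alpha=\theta_Q$.

To see this, add one prime $q$ at a time. Let $\alpha$ be given by the two degeneracy maps and $\alpha'$ by the two trace maps. Then $\alpha'\alpha$ is a $2\times 2$ matrix of Hecke operators with determinant $\chi(\varphi_q)^{-1}\theta_q$. Take $\beta=\chi(\varphi_q)\,\mathrm{adj}(\alpha'\alpha)\,\alpha'$, so that $\beta\alpha=\theta_q$. With $t(\varphi_q)$ expressed through $\eta_q$, the equation $\alpha\beta=\theta_q$ is an equation in the Iwahori–Hecke algebra. It holds on a Zariski dense set of unramified principal series, where $\alpha$ is bijective, and so it holds identically.

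**(M4)** There is a homomorphism $\lambda:\mathbf T\to\mathcal O$ taking $(t,\Psi_\mathfrak p)$ to $(\mathrm{tr}\rho,\psi_\mathfrak p)$, and $\mathcal T$ is the completed localization of $\mathbf T$ at $\ker\lambda$.

Indeed, $f$ lies in a Hida family [Wi]. By Jacquet–Langlands and Hida's independence of weight [H1], both rings are local rings of the reduced Zariski closure of the classical nearly ordinary eigensystems of determinant $\chi$. Shrinking the tame level adds no component through $x$, because by Lemma 1 the forms on such a component have the same tame conductor as $f$.

By (M1) and (M4) there is a surjection $R\to\mathcal T$.

## 4. Taylor–Wiles primes

Assume (Irr) in this section and the next. Put $a=\sum_{\mathfrak p\in P}\dim V^{G_\mathfrak p}$ and $r=d+a$. Kummer theory gives an inclusion
$$\mathcal K=(\mathcal O_H[1/p]^\times\otimes V)^{G_F}\subset H^1(G_S,V(1)).$$
Each complex conjugation fixes a line in $V$, and $V^{G_F}=0$. So Dirichlet's unit theorem gives $\dim\mathcal K=r$. The classes in $\mathcal K$ are locally trivial at all places not above $p$.

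**Lemma 3.** *There are $\sigma_1,\dots,\sigma_r\in G_{F(\mu_{p^\infty})}$, with $\rho(\sigma_i)$ non-scalar, such that $\kappa\mapsto(\kappa(\sigma_i))_i$ is an isomorphism $\mathcal K\to\bigoplus_iV/(\sigma_i-1)V$.*

*Proof.* Each summand is a line, so by induction it suffices to detect one class $\kappa\neq0$. The central subgroup $\mathrm{Gal}(H(\mu_{p^\infty})/H)$ acts on $V(1)$ by nontrivial scalars, so $H^1(H(\mu_{p^\infty})/F,V(1))=0$. Hence $v=\kappa(\gamma)\ne0$ for some $\gamma\in G_{H(\mu_{p^\infty})}$.

By (Irr) and Burnside's theorem there is $\sigma\in G_{F(\mu_{p^\infty})}$ with $\mathrm{tr}(v\rho(\sigma))\neq0$. Then $\rho(\sigma)$ is non-scalar and $v\notin(\sigma-1)V$. Since $\kappa(\gamma\sigma)=v+\kappa(\sigma)$, one of $\sigma$ and $\gamma\sigma$ detects $\kappa$. ∎

By Chebotarev's theorem, choose for each $N\geq 1$ a set $Q_N=\{q_{1,N},\dots,q_{r,N}\}$ of $r$ primes outside $S$ with norms $\equiv1\pmod{p^N}$, together with Frobenius elements $\varphi_{i,N}$ converging to $\sigma_i$ in $G_S$. Fix a generator of $\mathbb Z_p(1)$. Let $\tau_{i,N}$ be an element of the inertia group at $q_{i,N}$ whose tame character is this generator.

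Fix a nonprincipal ultrafilter on the positive integers. The words "$\lim$" and "almost all $N$" refer to it. Put $\mathbf G=\prod_NG_{S\cup Q_N}$. This group receives $G_F$ diagonally, contains $\varphi_i=(\varphi_{i,N})_N$ and $\tau_i=(\tau_{i,N})_N$, and has a homomorphism $\lim:\mathbf G\to G_S$. We have $\lim\varphi_i=\sigma_i$ and $\lim\tau_i=1$. We regard $\rho$, $\chi$ and $V$ as representations of $\mathbf G$ through $\lim$.

Let the $X_N$ be profinite sets. Call a map $\Phi$ from $\prod_NX_N$ to a finite-dimensional $E$-vector space *admissible* if $\Phi((x_N))=\lim\Phi_N(x_N)$ for some uniformly bounded continuous maps $\Phi_N$. A map to a complete local $E$-algebra is admissible if it is so modulo each power of the maximal ideal. Sums, products and linear images of admissible maps are admissible. We use two further properties.

**(A1)** If an open set contains the image of $\Phi$, then it contains the image of $\Phi_N$ for almost all $N$. Otherwise, choose offending points $x_N$ and take the limit. It follows that if $\Phi$ is a homomorphism or a cocycle, then for each $s$, almost all $\Phi_N$ are so modulo $p^s$.

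**(A2)** An admissible representation or cocycle of $\prod_NG_\mathfrak p$ is the pullback under $\lim$ of a continuous one. Indeed, $G_\mathfrak p$ is topologically finitely generated. So by (A1) there are only finitely many possibilities for $\Phi_N$ modulo $p^s$, and one of them occurs for almost all $N$.

**Lemma 4.** *Let $c:\mathbf G\to V$ be an admissible cocycle whose restriction to $G_\mathfrak p$ is a coboundary for every $\mathfrak p\in P$. Then $c$ is a coboundary.*

*Proof.* Let $W\subset V$ be the lattice of integral matrices, with the trace pairing $\langle\ ,\ \rangle$. After scaling, $c=\lim c_N$ with $c_N$ valued in $W$, and each $c|_{G_\mathfrak p}$ is a coboundary in $W$. Let $\kappa\in\mathcal K$. After scaling, $\kappa$ is represented by a cocycle in $W(1)$ that is a coboundary in $W(1)$ at each place of $S\setminus P$.

Fix $s$. For almost all $N$, the map $\bar c_N=c_N\bmod p^s$ is a cocycle on $G_{S\cup Q_N}$ by (A1), and it is a coboundary at each $\mathfrak p\in P$ by (A2). The local invariants of $\bar c_N\cup\kappa$ therefore vanish outside $Q_N$. At $q_{i,N}$ the class $\kappa$ is unramified, and for $N\ge s$ the invariant is $\langle\bar c_N(\tau_{i,N}),\kappa(\varphi_{i,N})\rangle$, up to a universal sign. The invariants sum to zero. Taking the limit in $N$ and then in $s$ gives
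$$\sum_i\langle c(\tau_i),\kappa(\sigma_i)\rangle=0\qquad\text{for all }\kappa\in\mathcal K.$$
The tame relation gives $c(\tau_i)\in V^{\sigma_i}$, and $V^{\sigma_i}$ is dual to $V/(\sigma_i-1)V$. By Lemma 3, $c(\tau_i)=0$ for all $i$.

So for almost all $N$ the cocycle $\bar c_N$ is unramified at $Q_N$, and lies in the finite set $Z^1(G_S,W/p^s)$. Hence $c$ is the pullback of a continuous cocycle of $G_S$. The restriction of that cocycle to $G_H$ is a homomorphism to $V$. It is unramified above $p$ by hypothesis, and unramified elsewhere because $V$ is torsion-free. It vanishes because the class number of $H$ is finite. Finally $H^1(H/F,V)=0$. ∎

Write $z$ for a list of $3|P|$ variables.

**Proposition 5.** *Let $A$ be a complete Noetherian local $E$-algebra with residue field $E$. Let $t_A:\mathbf G\to A$ be an admissible pseudocharacter of determinant $\chi$ lifting $\mathrm{tr}\rho$. Let $\psi_{\mathfrak p,A}$ be continuous lifts of the $\psi_\mathfrak p$ satisfying (2). If the values of these maps topologically generate $A$, then $A[[z]]$ is a quotient of $C[[x_1,\dots,x_a]]$.*

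*Proof.* Let $\rho_A$ be a lift of $\rho$ with trace $t_A$. Its entries are $A$-linear combinations of the functions $\gamma\mapsto t_A(\gamma h)$ with $h\in G_F$. So $\rho_A$ is admissible, and it is continuous on each $G_\mathfrak p$ by (A2).

Regard $z$ as the coordinates of trace zero matrices $Z_\mathfrak p$, one for each $\mathfrak p\in P$. The pairs $(e^{Z_\mathfrak p}\rho_Ae^{-Z_\mathfrak p}|_{G_\mathfrak p},\psi_{\mathfrak p,A})$ define a map $C\to A[[z]]$. We show that its relative tangent space has dimension at most $a$.

Take a tangent vector of $A[[z]]$ that is trivial on $C$. It carries $\rho_A$ to $(1+\varepsilon c)\rho$ for an admissible cocycle $c$. Up to sign, $c|_{G_\mathfrak p}$ is the coboundary of the derivative $\dot Z_\mathfrak p$. By Lemma 4, $c$ is a coboundary. The tangent vector therefore kills the values of $t_A$. It also kills those of the $\psi_{\mathfrak p,A}$, so it is trivial on $A$. Hence $c=0$, and the tangent vector is determined by $(\dot Z_\mathfrak p)\in\bigoplus_\mathfrak pV^{G_\mathfrak p}$. ∎

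## 5. Patching

Write $M_N=M_{Q_N}$, $\mathbf T_N=\mathbf T_{Q_N}$ and $\mathbf T^*=\prod_N\mathbf T_N$. Let $\Lambda_\infty=\Lambda[[y_1,\dots,y_r]]$ act on $M_N$ by $1+y_i=\eta_{q_{i,N}}(\tau_{i,N})$. Put $\mathfrak a=(w,y)$ and $\widehat\Lambda_\infty=E[[w,y]]$.

### Step 1. The patched module

For a sequence of $\mathcal O$-modules $L_N$, let $\mathcal U(L_N)$ be the quotient of $\prod_NL_N$ by the sequences that, for each $s$, lie in $p^sL_N$ for almost all $N$. If the sequence is a constant finite free module $L$, then $\lim$ identifies $\mathcal U(L)$ with $L$. Define a $\mathbf T^*$-module
$$\mathcal M_k=\mathcal U(M_N/\mathfrak a^k)[1/p].$$

By (M2), choose isomorphisms $M_N\simeq\Lambda[\Delta_{Q_N}]^{m_N}$. For fixed $k,s$ and large $N$, they give $M_N/(\mathfrak a^k,p^s)\simeq(\Lambda_\infty/(\mathfrak a^k,p^s))^{m_N}$. Therefore
$$\mathcal M_k\simeq(\widehat\Lambda_\infty/\mathfrak a^k)\otimes_E\mathcal M_1,$$
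compatibly in $k$. In the same way, $\mathcal M_k/(y)=\mathcal U(M^0_{Q_N}/(w)^k)[1/p]$.

Let $\theta=(\theta_{Q_N})_N\in\mathbf T^*$. By (M3), its action on $\mathcal M_1$ factors through the finite-dimensional space $(M/(w))[1/p]^{\oplus2^r}$. So $\theta$ satisfies a nonzero polynomial over $E$ on $\mathcal M_1$, and hence on each $\mathcal M_k$. Consequently $\mathcal M_k$ is the direct sum of a part on which $\theta$ is nilpotent and a part $\mathcal M'_k$ on which it is invertible.

The summand $\mathcal M'_k$ is free over $\widehat\Lambda_\infty/\mathfrak a^k$, of finite rank $\dim\mathcal M_1'$. So $\mathcal M'=\varprojlim\mathcal M'_k$ is finite free over $\widehat\Lambda_\infty$.

By (M3) again, $\mathcal M'/(y)$ is the sum of $2^r$ copies of the part of $M\otimes_\Lambda E[[w]]$ on which
$$\theta_\infty=\prod_i\big(4\chi(\sigma_i)-t(\sigma_i)^2\big)\in\mathbf T$$
is invertible. Under this identification $t(\gamma)$ acts as $t(\lim\gamma)$ for $\gamma\in\mathbf G$, and the actions of $\Psi_\mathfrak p$ agree. Each $\rho(\sigma_i)$ has distinct eigenvalues, so $\lambda(\theta_\infty)\ne0$. Thus this part contains the nonzero summand $M_x=M\otimes_{\mathbf T}\mathcal T$.

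The $\widehat\Lambda_\infty$-algebra generated by $\mathbf T^*$ in $\mathrm{End}(\mathcal M')$ is a finite product of complete local rings. Choose a factor $A$ whose corresponding summand $M_\infty\neq0$ satisfies
$$M_\infty/(y)\subset M_x^{\oplus2^r}.\tag3$$
Then $M_\infty$ is finite free over $\widehat\Lambda_\infty$ and faithful over $A$. In particular $\dim A=d+r$.

### Step 2. The ring $A$ satisfies the hypotheses of Proposition 5

Let $A_k$ be the image of $A$ in $\mathrm{End}_E(M_\infty/\mathfrak a^k)$. These quotients are cofinal among the Artinian quotients of $A$.

We first show that $\mathbf T^*\to A_k$ is admissible. Choose $s(N)\to\infty$ such that, for large $N$, the module $M_N/(\mathfrak a^k,p^{s(N)})$ is free over $\mathcal O/p^{s(N)}$. Choosing a coordinate on this module for each $N$ and taking the limit gives a linear form on $\mathcal M_k$. These forms separate points, so their restrictions span the dual of the finite-dimensional space $M_\infty/\mathfrak a^k$. The associated matrix coefficients are limits of uniformly bounded locally constant functions on $\mathbf T_N$, as required.

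By (M1) we obtain admissible maps $t_A$, $\psi_{\mathfrak p,A}$ and $\eta_i$ with values in $A$. They are defined on $\mathbf G$, $\prod_NG_\mathfrak p$ and $\prod_NG_{q_{i,N}}$ respectively. By (A2), $\psi_{\mathfrak p,A}$ comes from a continuous character of $G_\mathfrak p$. Identity (2) holds, and by (3) the pair $(t_A,\psi_{\mathfrak p,A})$ lifts $(\mathrm{tr}\rho,\psi_\mathfrak p)$.

The image $A_k^\circ$ of $\mathbf T^*$ is an $\mathcal O$-order in $A_k$. Let $A_k'\subset A_k^\circ$ be the $\mathcal O$-subalgebra generated by the values of the three kinds of maps. By (A1), the map $\mathbf T^*\to A_k^\circ/p$ is a limit of continuous $\mathcal O$-algebra homomorphisms $\mathbf T_N\to A_k^\circ/p$. Almost all of these carry the generators in (M1) into the image of $A_k'$. So $A_k'=A_k^\circ$ by Nakayama's lemma.

Finally, $\eta_i(\gamma)$ is a root of
$$X^2-t_A(\gamma)X+\chi(\gamma).\tag4$$
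It follows that $A$ has residue field $E$. When $\rho(\gamma)$ is non-scalar, the roots of (4) are residually distinct, so by Hensel's lemma they lie in the closed $E$-subalgebra generated by $t_A(\gamma)$. Such $\gamma$ generate $\prod_NG_{q_{i,N}}$, because they form the complement of a proper subgroup. Hence the values of $t_A$ and the $\psi_{\mathfrak p,A}$ topologically generate $A$.

### Step 3. The structure of $A$, and a map to $R$

Proposition 5 gives a surjection $C[[x_1,\dots,x_a]]\to A[[z]]$. The source is a domain of dimension $2d+3|P|+a$. The target has dimension $d+r+3|P|$, which is the same number. Therefore
$$A[[z]]\simeq C[[x_1,\dots,x_a]].\tag5$$
In particular $A$ is Cohen–Macaulay, and so it is finite free over $\widehat\Lambda_\infty$.

Let $B$ be an Artinian quotient of $R$. Let $A'\subset A\times B$ be the closed $E$-subalgebra generated by the pairs $(t_A(\gamma),\mathrm{tr}\rho_B(\lim\gamma))$ and $(\psi_{\mathfrak p,A}(g),\psi_{\mathfrak p,B}(g))$. It is local and surjects onto $A$ with finite-dimensional kernel, so it is complete Noetherian.

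Proposition 5 applies to $A'$, and the same dimension count shows that $A'\to A$ is an isomorphism. The second projection then gives a map $A\to B$. Passing to the limit over $B$, we obtain a surjection $A\to R$ compatible with the traces and the characters.

The elements $\eta_i(\varphi_i)$ and $\eta_i(\varphi_i\tau_i)=\eta_i(\varphi_i)(1+y_i)$ both map to roots of $X^2-\mathrm{tr}\rho_R(\sigma_i)X+\chi(\sigma_i)$. They lift the same simple residual root, so $y_i$ maps to $0$. We thus have surjections
$$\bar A:=A/(y)\longrightarrow R\longrightarrow\mathcal T.\tag6$$

### Step 4. Faithfulness

By (3) and Step 2, $\bar A$ acts on $M_\infty/(y)$ through the composite (6). It therefore suffices to prove that this action is faithful.

Let $\mathfrak q\subset A$ be an associated prime of $\bar A$. As $\bar A$ is free over $E[[w]]$, no $w_j$ lies in $\mathfrak q$. For each $\mathfrak p$, some $w_j=\psi_{\mathfrak p,A}(\gamma_j)-1$ comes from $\mathfrak m_{C_\mathfrak p}$. By (5) and the end of §2, $A[[z]]$ is therefore regular at $(\mathfrak q,z)$. By flat descent, $A_\mathfrak q$ is regular.

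The module $(M_\infty)_\mathfrak q$ is nonzero and maximal Cohen–Macaulay, so it is free over $A_\mathfrak q$. Thus the annihilator of $M_\infty/(y)$ in $\bar A$ vanishes after localization at every associated prime. Hence it is zero.

Both maps in (6) are therefore isomorphisms. So $R\simeq\mathcal T$ is free over $E[[w]]$, and it is the quotient of (5) by the regular sequence $(z,y)$.

The type and the multiplicity of $C$ are the products of those of its factors. Dividing by a regular sequence preserves the type and does not decrease the multiplicity. This proves all of Theorem A except part (2), which is proved in the next section.

## 6. The regulator

Fix embeddings of $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_p$ and in $\mathbb C$. They give a decomposition group $G_p\subset G_\mathbb Q$ and a complex conjugation $\iota$. Superscripts $\pm$ denote the eigenspaces of $\iota$. Put $G=\mathrm{Gal}(H/\mathbb Q)$ and $U=\mathcal O_H^\times\otimes\overline{\mathbb Q}$.

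Take a model of $V$ over $\overline{\mathbb Q}$ and put $\mathbf V=\mathrm{Ind}_F^\mathbb QV=\bigoplus_{i=1}^dV_i$. Mackey's formula gives a $G_p$-stable subspace
$$Y=\bigoplus_\mathfrak p\mathrm{Ind}_{G_\mathfrak p}^{G_p}\mathfrak b_\mathfrak p=\bigoplus_iY_i,$$
where each $Y_i$ is either $V_i$ or a Borel subalgebra of $V_i$. Its dimension is $2d+\sum_{P_{\rm irr}}n_\mathfrak p$. By Dirichlet's theorem, $X=\mathrm{Hom}_G(\mathbf V,U)$ has dimension $d$.

**Definition.** Let $d-\delta$ be the rank over $\overline{\mathbb Q}_p$ of the matrix of the pairing
$$X\times Y\to\overline{\mathbb Q}_p,\qquad(\phi,v)\mapsto\log_p\phi(v).\tag7$$

### Proof of Theorem A(2)

At an irregular prime, condition (1) is vacuous to first order. By Lemma 2, the tangent space of $R$ is therefore
$$\mathrm{Sel}\oplus\bigoplus_{\mathfrak p\in P_{\rm irr}}\mathrm{Hom}(G_\mathfrak p,E),\qquad \mathrm{Sel}=\ker\Big(H^1(G_S,V)\to\bigoplus_{\mathfrak p\in P}H^1(G_\mathfrak p,V/\mathfrak b_\mathfrak p)\Big).\tag8$$

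We compute $\mathrm{Sel}$ as in [BD], after extending scalars to $\overline{\mathbb Q}_p$. Shapiro's lemma and class field theory identify $H^1(G_S,V)$ with the $G$-equivariant homomorphisms $(\mathcal O_H\otimes\mathbb Z_p)^\times\to\mathbf V$ that kill $\mathcal O_H^\times$. Every equivariant homomorphism has the form
$$u\mapsto\sum_{g\in G}\log_p(g^{-1}u)\,gv$$
for a unique $v\in\mathbf V$.

The maps $v\mapsto\sum_g\ell(gv)\,g^{-1}u$, with $\ell\in\mathbf V^*$ and $u\in U$, span $X$. So the homomorphism kills $\mathcal O_H^\times$ exactly when $\log_p\phi(v)=0$ for all $\phi\in X$.

Its values on the local units at the chosen prime of $H$ span the $G_p$-module generated by $v$. Since $(\mathbf V/Y)^{G_p}=0$, the local condition can be tested on inertia, and it says that $v\in Y$.

Thus $\mathrm{Sel}$ is the right kernel of the matrix of (7), and has dimension $\dim Y-d+\delta$. Since $\dim\mathrm{Hom}(G_\mathfrak p,E)=n_\mathfrak p+1$, the formula follows from (8). ∎

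This computation does not use (Irr). As $R$ always surjects onto $\mathcal T$, regularity together with $\delta=0$ implies smoothness even without (Irr).

### Proof of Theorem B(1)

We use two theorems of transcendence theory.

* **Baker–Brumer** [Br]. The map $\log_p:U\to\overline{\mathbb Q}_p$ is injective.
* **Waldschmidt–Roy** ([R, Cor. 1]; see also [M, §2.2]). Consider a matrix with $m$ rows whose entries are $\overline{\mathbb Q}$-linear combinations of $p$-adic logarithms of algebraic numbers. Suppose that whenever an $m'$-dimensional $\overline{\mathbb Q}$-subspace on the left annihilates a $\overline{\mathbb Q}$-subspace of codimension $\ell'$ on the right, we have $\ell'\ge\vartheta m'$. Then the rank is at least $\vartheta m/(1+\vartheta)$.

We check the hypothesis for (7) with $\vartheta=2$.

Let $G'\trianglelefteq G$ be the subgroup fixing the Galois closure of $F$. It preserves each $V_i$ and contains every conjugate of $\iota$. It acts irreducibly on each $V_i$. This is clear if $F/\mathbb Q$ is Galois. In the $A_5$ case, its image is a nontrivial normal subgroup of $A_5$.

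The average of the conjugates of $\iota$ is central in $\overline{\mathbb Q}[G]$. Each conjugate has trace $-1$ on $V$, so this average acts as $-1/3$ on $V$, and hence on $\mathbf V$. Every quotient representation $\mathbf W$ of $\mathbf V$ therefore satisfies $\dim\mathbf W^-=2\dim\mathbf W^+$.

For each $i$, the condition $(1-\iota)\,b\,Y_i=V_i^-$ on $b\in\overline{\mathbb Q}[G']$ is Zariski open. It is nonempty by Burnside's theorem. Choose $b$ satisfying all $d$ conditions. Then $(1-\iota)b$ maps the image of $Y$ in $\mathbf W$ onto $\mathbf W^-$. So that image has dimension at least $2\dim\mathbf W^+$.

Now let $X'\subset X$ be a $\overline{\mathbb Q}$-subspace, and take $\mathbf W=\mathbf V/\bigcap_{\phi\in X'}\ker\phi$. By Baker–Brumer, the annihilator of $X'$ in $Y$ is the kernel of $Y\to\mathbf W$. Its codimension is at least
$$2\dim\mathbf W^+=2\dim\mathrm{Hom}_G(\mathbf W,U)\ge2\dim X'.$$
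So (7) has rank at least $2d/3$. For $d=2$ this forces $\delta=0$, and Theorem A(2) gives the last assertion. ∎

### Proof of Theorem B(2)

The weak $p$-adic Schanuel conjecture says that $\mathbb Q$-linearly independent $p$-adic logarithms of algebraic numbers are algebraically independent. Under it, the rank of (7) is at least the rank obtained by replacing $\log_p$ with the linear form $\lambda_\infty:U\to\mathbb C$ given by $u\mapsto\log|u|$.

Extend scalars to $\mathbb C$, and suppose that $\phi\in X$ satisfies $\lambda_\infty\phi(Y)=0$. Since $\lambda_\infty$ is $\iota$-invariant, $\lambda_\infty\phi(\mathbf V^-)=0$ as well.

The trace form is nondegenerate on the plane $V_i^-$ and degenerate on every Borel subalgebra. Hence $Y+\mathbf V^-=\mathbf V$, and $\lambda_\infty$ kills the $G$-stable space $\phi(\mathbf V)$. By Dirichlet's theorem the $G$-translates of $\lambda_\infty$ span the dual of $U$, so $\phi=0$. The rank is therefore $d$. ∎

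**Remark.** Suppose $\rho$ is induced from a totally real quadratic extension $K/F$, with character $\varepsilon_K$. Then $\mathbf V^+=\mathrm{Ind}_F^\mathbb Q\varepsilon_K$, the representation $\mathbf V^-$ does not occur in $U$, and $Y$ surjects onto $\mathbf V^+$. So $\delta$ is the Leopoldt defect of $K$ minus that of $F$. Under (Irr), smoothness at such a regular point is thus *equivalent* to the relative Leopoldt conjecture for $K/F$.

## 7. Proof of Theorem C

Here $\rho$ is unramified at $p$ and $\mathbb Q(\mu_{p^\infty})$ is totally ramified at $p$, so (Irr) holds. We have $Y=\mathbf V$ and $\dim X=1$. Baker–Brumer gives $\delta=0$, and hence $\dim H^1(\mathbb Q,V)=2$. Part (1) is now Theorem A.

**Part (2).** We first check that $\mathcal T$ is also the completed local ring of Hida's full Hecke algebra, which includes the $U_\ell$ for $\ell$ dividing the level. By Lemma 1 every Hida family through $x$ is new, so that local ring is reduced. On each family, $U_\ell$ is the trace of Frobenius on the inertia coinvariants. Inertia acts through the fixed finite group $\rho(I_\ell)$, so this trace is an average of values of the pseudocharacter. It therefore lies in $\mathcal T$.

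The twist that identifies $\mathcal T$ with the local ring of the eigencurve is trivial modulo $w=w_1$, and $w=0$ is the weight one fibre. Hida's duality $(T,h)\mapsto a_1(Th)$ identifies $S_1^\dagger[\mathfrak m^2]$ with the dual of $\mathcal T/(w,\mathfrak m^2)$.

The hyperplane $a_1=0$ is thus the tangent space of $\mathcal T/(w)=R/(w)$. By (8), this tangent space is
$$H^1(\mathbb Q,V)\oplus\mathrm{Hom}(G_p/I_p,E).$$
It has dimension $3$, so $\dim S_1^\dagger[\mathfrak m^2]=4$. The coefficient $a_p$ is the derivative of $U_p=\Psi_p(\mathrm{Frob}_p)$. It vanishes exactly on the summand $H^1(\mathbb Q,V)$.

**Part (3).** We normalize $\mathcal H$ as in [BMP]. Ohta [O] gives an exact sequence of $\mathcal T$-modules
$$0\to\mathcal T\to\mathcal H\to\mathrm{Hom}_{E[[w]]}(\mathcal T,E[[w]])\to0.$$
The right-hand term is the canonical module, which needs exactly three generators by part (1). So $\dim\mathcal H/\mathfrak m\mathcal H$ is $3$ or $4$.

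By the Eichler–Shimura relation, $\mathcal T[G_\mathbb Q]$ acts on $\mathcal H$ through its Cayley–Hamilton quotient, which is $M_2(\mathcal T)$. Hence $\mathcal H\simeq\mathcal L\oplus\mathcal L$ for some $\mathcal T$-module $\mathcal L$, and $\mathcal H/\mathfrak m\mathcal H$ is a sum of copies of $\rho$. It must be $\rho\oplus\rho$.

If the sequence split, the Krull–Schmidt theorem would make $\mathcal T$ a direct summand of $\mathcal L$. Comparing ranks over $E[[w]]$ would give $\mathcal L\simeq\mathcal T$. This is impossible, since $\mathcal L$ needs two generators. ∎
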